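# Classification of traveling fronts in the free boundary model of Bunsen flames

Claude

*Autonomous unpublished manuscript*

**Abstract.** At high activation energy, a steady premixed flame is described by the free boundary problem
$$
\begin{cases}\Delta u+c\,\partial_yu=0&\text{in }\{u<1\}\subset\mathbb R^N,\\ |\nabla u|=1&\text{on }\partial\{u<1\}.\end{cases}
$$
Hamel and Monneau showed that for $N=2$ its fronts are flat or V-shaped. We construct and classify the fronts in every dimension, without assuming symmetry, monotonicity or a shape at infinity. For each $c>1$ they are in bijection with the nonzero finite measures on $\mathbb S^{N-2}$. The free boundary is always a convex graph, located up to a universal error by an explicit integral of the measure. In particular, the axisymmetric flame in $\mathbb R^3$ exists and is unique up to translation.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The equation for the level sets. 4. The two-point estimate. 5. Existence and uniqueness.

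## 1. Introduction

The free boundary problem
$$
\partial_tU=\Delta U\quad\text{in }\{U<1\},\qquad |\nabla U|=1\quad\text{on }\partial\{U<1\}
$$
is the high activation energy limit of the equidiffusional model of premixed combustion [BCN90, CV95]. Here $U$ is the temperature, $\{U<1\}$ is the fresh gas, and the reaction takes place on the free boundary. Write points of $\mathbb R^N$ as $X=(x,y)\in\mathbb R^{N-1}\times\mathbb R$. A flame that is steady in a uniform flow of speed $c>0$, like the flame on a Bunsen burner, is a traveling wave $U=u(x,y-ct)$. Its profile solves
$$
\begin{cases}
\Delta u+c\,\partial_yu=0,\quad 0<u<1&\text{in }\Omega,\\
u=1,\quad|\nabla u|=1&\text{on }\Gamma:=\partial\Omega,
\end{cases}\tag{1.1}
$$
and $u=1$ in the burnt region $\Omega^c$. The flat flame $u=\min\{1,e^{-y}\}$ has speed $c=1$.

### 1.1. Conical flames

Bonnet and Hamel [BH99] constructed V-shaped flames in the plane for the model with a smooth reaction term. Hamel and Monneau [HM02] then studied (1.1) for $N=2$. They obtained a V-shaped solution, and they proved a Serrin-type theorem stating that the solutions are flat or V-shaped.

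The physical dimension is $N=3$. To our knowledge, for $N\ge3$ neither a classification nor the existence of an axisymmetric conical solution of (1.1) was known. A planar flame has only two asymptotic directions, and the corresponding flat flames determine its position. For $N\geq 3$ there is a continuum of directions, and curvature displaces the flame by an unbounded amount. For a smooth reaction term, this obstruction to exactly conical flames appears in [HM00].

### 1.2. Curved fronts in related models

For reaction–diffusion equations, axisymmetric and pyramidal fronts were constructed in [HMR05, Ta07, WB16]. Wang [Wa20] studied the Lipschitz property of bistable and combustion fronts and their blow-down limits. For the Fisher–KPP equation, the linearization at $u=0$ leads to a description of entire solutions by measures [HN01, GWZ26].

The work closest to ours is that of Monneau, Roquejoffre and Roussier-Michon [MRR13] on forced mean curvature flow. They introduced, as barriers, the functions
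$$
\phi_\mu(x):=2c\log\int_{\mathbb S^{N-2}}\exp\Big(\frac m{2c}\,\theta\cdot x\Big)\,d\mu(\theta),\qquad m:=\sqrt{c^2-1},\tag{1.2}
$$
and constructed traveling graphs with any prescribed asymptotic cone. Their error is $o(|x|)$ in general. It is $O(1)$ for finitely many facets, and for a special class of measures when $N=3$. We show that the functions (1.2) describe all the fronts of (1.1).

### 1.3. Main results

**Definition 1.1 (Front).** A *front of speed $c$* is a solution $u\in C^2(\overline\Omega)$ of (1.1), with $\Omega$ open and $\Gamma\neq\emptyset$, that has the following properties.

* (i) *Regularity.* The set $\Omega$ is uniformly $C^{2,\gamma}$ for some $\gamma\in(0,1)$. That is, in a ball of fixed radius around each point of $\Gamma$, it is the region above a graph, in suitable coordinates, with a fixed bound on the $C^{2,\gamma}$ norm.
* (ii) *Decay.* We have $u(X)\to0$ as $\operatorname{dist}(X,\Omega^c)\to\infty$.
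* (iii) *Thickness.* There is $M$ such that each point of $\Gamma$ is within distance $M$ of a ball of radius $N$ contained in $\Omega^c$.

Throughout, *measure* means a nonzero, finite, nonnegative Borel measure on $\mathbb S^{N-2}$.

**Theorem 1.2 (Classification).** *Let $N\ge2$. There is no front of speed $c<1$, and the fronts of speed $1$ are the translates of $\min\{1,e^{-y}\}$. Let $c>1$ and $L:=78(N-1)c^2$.*

* *(a) For every front of speed $c$, we have $\Omega=\{y>\phi(x)\}$ with $\phi$ smooth and convex, and $\log u$ is convex in $\Omega$. There is exactly one measure $\mu$ such that*
$$
|\phi(x)-\phi_\mu(x')|\le m\sqrt{|x-x'|^2+L^2}\qquad\text{for all }x,x'\in\mathbb R^{N-1}.\tag{1.3}
$$
* *(b) For every measure $\mu$, exactly one front of speed $c$ satisfies (1.3).*

For $x=x'$, estimate (1.3) gives $|\phi-\phi_\mu|\le mL$. For distant points it is asymptotically sharp, and this is what determines $\mu$.

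**Corollary 1.3 (Conical and pyramidal flames).** *Let $c>1$.*

* *(a) Up to translation in $y$, there is exactly one front that is radial in $x$. It satisfies*
$$
\phi(x)=m|x|-c(N-2)\log|x|+\mathrm{const}+o(1)\qquad\text{as }|x|\to\infty .
$$
* *(b) Every front has the asymptotic cone $\phi_\infty(x):=\lim_{t\to\infty}\phi(tx)/t=m\max_{\theta\in\operatorname{supp}\mu}\theta\cdot x$. The difference $\phi-\phi_\infty$ is bounded if and only if $\operatorname{supp}\mu$ is finite.*
* *(c) Let $\theta_1,\dots,\theta_k\in\mathbb S^{N-2}$ be distinct, and let $b_1,\dots,b_k\in\mathbb R$. There is exactly one front for which $\phi-\max_i(m\theta_i\cdot x+b_i)$ is bounded and $\phi(t\theta_i)-mt\to b_i$ as $t\to\infty$ for each $i$.*

**Remark 1.4 (The plane).** For $N=2$, a measure has one atom or two. These cases give the flat and the V-shaped flames of [HM02].

**Remark 1.5 (Thickness).** Hypothesis (iii) holds whenever $\Gamma$ is a Lipschitz graph. A condition of this kind is also part of the definition of a transition front in [BH12]. It cannot be omitted. Indeed, for $N\ge4$ the function $u=((N-3)/|x|)^{N-3}$ on $\{|x|>N-3\}$ solves (1.1) for every $c$ and satisfies (i) and (ii).

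The proof has three parts. First, the discrepancy $u-|\nabla u|$ is nonnegative. This bounds the speed of $\Gamma$ from below in terms of its curvature, and forces $\Gamma$ to be a graph. Second, we compare the level sets of $u$ with solutions of the viscous eikonal equation satisfied by (1.2). We do this by doubling variables, with a kernel whose Legendre transform is of the order of the square root of the defect in the eikonal equation. The comparison needs no smallness, so it remains valid at edges and tips. Third, we apply the comparison twice: to recover $\mu$ from a front, and to control approximate fronts built from $\mu$.

Section 2 establishes the graph property, and Section 3 rewrites (1.1) on a half-space. Section 4 contains the comparison. The main results are proved in Section 5.

**Notation**

| Symbol | Meaning |
|---|---|
| $d$, $\beta$ | $N-1$ and $m/c=\sqrt{1-c^{-2}}$ |
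| $\rho(\xi)$ | $\sqrt{c^{-2}+\lvert\xi\rvert^2}$, for $\xi\in\mathbb R^d$ |
| $r$, $q$ | $1-\rho(\xi)$ and $\sqrt r$, for $\lvert\xi\rvert\le\beta$ |
| $f(x,s)$ | height of the level set $\{u=e^{-s}\}$, divided by $c$ |
| $\nabla f$, $\Delta f$, $Df$ | gradient and Laplacian in $x$; full gradient in $(x,s)$ |
| $E[f]$, $F[h]$ | the operators in (3.2) and (4.1) |
| $P[v]$ | $v^TPv$, for a symmetric matrix $P$ |

## 2. Preliminaries

By hypothesis (i) and the Schauder estimates, a front has bounded local $C^{2,\gamma}$ norms up to $\Gamma$. Hence, if $X_k\in\Gamma$, a subsequence of $u(\cdot+X_k)$ converges to a front whose free boundary contains the origin. By (ii) and interior estimates, $\nabla u\to0$ as $\operatorname{dist}(\cdot,\Omega^c)\to\infty$.

### 2.1. The maximum principle and the discrepancy

The first lemma is a variant of the maximum principle in [BCN97].

**Lemma 2.1 (Maximum principle).** *Let $u$ be a front, and let $w\in C^1(\overline\Omega)$ be a bounded solution of $\Delta w+c\,\partial_yw=0$ in $\Omega$. Suppose that $w\ge0$ on $\Gamma$ and that $w\to0$ as $\operatorname{dist}(\cdot,\Omega^c)\to\infty$. Then $w\ge0$.*

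*Proof.* The negative part $w^-$, extended by zero, is a weak subsolution in $\mathbb R^N$. Suppose that $\sigma:=\sup w^->0$. The points where $w^-\ge\sigma/2$ are at bounded distance from $\Gamma$. By (iii), they are at bounded distance from a ball of radius $N$ on which $w^-=0$. The weak Harnack inequality [GT, Theorem 8.18] for $\sigma-w^-$ gives $\sigma-w^-\ge\kappa\sigma$ at all these points, for a fixed $\kappa>0$. This contradicts the definition of $\sigma$. ∎

In particular, two fronts of the same speed satisfy
$$
\Omega_1\subset\Omega_2\quad\Longrightarrow\quad u_2\le u_1.\tag{2.1}
$$

On $\Gamma$, let $\nu:=-\nabla u$ be the unit normal pointing into $\Omega$, and let $H:=-\operatorname{div}_\Gamma\nu$. The normal speed of the flame is $c\nu_y$. The next lemma gives a gradient bound of Modica type [Mo85]. Its second part uses the fact that speed and curvature differ by the normal derivative of a discrepancy, as in [AT25, Section 3].

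**Lemma 2.2 (Discrepancy and curvature).** *Every front satisfies $|\nabla u|\le u$ in $\Omega$ and $c\nu_y\ge1+H$ on $\Gamma$.*

*Proof.* Lemma 2.1 gives $u+\partial_eu\ge0$ for every unit vector $e$, which is the first claim. At $X\in\Gamma$, this function vanishes for $e=\nu(X)$. Its derivative in the direction $\nu$ is therefore nonnegative, that is, $u_{\nu\nu}\ge1$. Finally, $c\nu_y=\Delta u=u_{\nu\nu}+H$. ∎

### 2.2. The graph property

**Proposition 2.3.** *For every front, $\Omega=\{y>\phi(x)\}$ with $\phi$ Lipschitz.*

*Proof.* *Step 1. Burnt balls expand.* Let $B_N(X_0)\subset\Omega^c$, and put $R(t):=N-\frac12+\frac t{2N}$. We claim that the closed balls of center $X_0-cte_N$ and radius $R(t)$, for $t\geq0$, do not meet $\overline\Omega$.

Otherwise there is a first contact, at some $t>0$ and $X\in\Gamma$. There $\nu$ is the outer normal of the ball, and $H\ge-(N-1)/R(t)$. The function $|X-X_0+cte_N|-R(t)$ has nonpositive derivative at that time, so $c\nu_y\le\frac1{2N}$. However, Lemma 2.2 gives
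$$
c\nu_y\ge1-\frac{N-1}{N-\frac12}>\frac1{2N}.
$$
This proves the claim.

Each point of $\Omega^c$ is within $M+2N$ of such a center $X_0$. With $t_0:=4N(M+2N)$, it follows that $\Omega^c-te\subset\Omega^c$, or equivalently
$$
\Omega+te\subset\Omega,\qquad\text{whenever }t\ge t_0\text{ and }|e-ce_N|\le\tfrac1{4N}.\tag{2.2}
$$

*Step 2. The set $\Omega$ is connected.* No component of $\Omega$ stays at bounded distance from $\Gamma$. Otherwise Lemma 2.1 would apply to the function equal to $u-1$ on that component and to $0$ on the others. If $\operatorname{dist}(X,\Omega^c)>ct_0$, then by (2.2) the upward vertical ray from $X$ lies in $\Omega$. By (2.2) again, any two such rays meet a common ball contained in $\Omega$.

*Step 3. Sliding.* We use the sliding method, as in [BCN97]. Fix $e$ with $|e-ce_N|<\frac1{4N}$. By (2.2) and (ii),
$$
u(X+te)\to0\quad\text{as }t\to\infty,\qquad\text{for }X\in\Omega.\tag{2.3}
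$$
Let $t_*$ be the infimum of all $t_1\ge0$ such that $\Omega+te\subset\Omega$ for every $t\ge t_1$. By (2.1) and continuity, $u(\cdot+t_*e)\le u$.

Suppose that $t_*>0$. By minimality, there are $X_k\in\Gamma$ with $\operatorname{dist}(X_k+t_*e,\Omega^c)\to0$. Let $\tilde u$ be a limit of $u(\cdot+X_k)$, with fresh region $\tilde\Omega$. Then $w:=\tilde u-\tilde u(\cdot+t_*e)\ge0$. Hence $\tilde\Omega\subset\tilde\Omega-t_*e$, and the two boundaries touch at the origin. The free boundary condition gives $w(0)=0$ and $\nabla w(0)=0$. By Hopf's lemma and Step 2, $w\equiv0$ in $\tilde\Omega$. This contradicts (2.3) for the front $\tilde u$.

Thus $t_*=0$, and $\Omega$ is mapped into itself by all translations in a circular cone around $e_N$. Since $\Gamma\ne\emptyset$, it is a Lipschitz epigraph. ∎

## 3. The equation for the level sets

Let $u$ be a front. By Proposition 2.3, $-u_y\ge\kappa$ on $\Gamma$ for some $\kappa>0$. Lemma 2.1 then gives $-u_y\ge\kappa u$ in $\Omega$. We may therefore make the partial hodograph transform [KN77]
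$$
u\big(x,cf(x,s)\big)=e^{-s},\qquad (x,s)\in\mathbb R^d\times[0,\infty).
$$
Then $\phi=cf(\cdot,0)$, and
$$
f_s=-\frac u{cu_y},\qquad\nabla f=-\frac{\nabla_xu}{cu_y},\qquad\frac{\rho(\nabla f)}{f_s}=\frac{|\nabla u|}u.\tag{3.1}
$$
In particular $\rho(\nabla f)\le f_s\le1/(c\kappa)$. Define
$$
Qf:=\Delta f-\frac{2\nabla f\cdot\nabla f_s}{f_s}+\frac{\rho(\nabla f)^2}{f_s^2}f_{ss},\qquad E[f]:=Qf-1+\frac{\rho(\nabla f)^2}{f_s}.\tag{3.2}
$$
Taking the Laplacian in $(x,y)$ of the identity $y=cf(x,-\log u)$ gives $Qf=f_s\,\Delta\log u$. Hence (1.1) is equivalent to
$$
E[f]=0\quad\text{for }s>0,\qquad f_s=\rho(\nabla f)\quad\text{for }s=0.\tag{3.3}
$$

The operator $E$ is elliptic and involves only $Df$ and $D^2f$. Consequently, derivatives of solutions and differences of solutions satisfy linear elliptic equations with no zeroth order term.

**Lemma 3.1 (Regularity).** *Let $I=[0,\infty)$, or $I=[0,j]$ with $j\ge2$. Let $f\in C^2(\mathbb R^d\times I)$ solve $E[f]=k$, with $f_s=\rho(\nabla f)$ on the boundary. Suppose that $k$ is $3$-Lipschitz, and that $Df$ takes values in a compact convex set $\mathcal K\subset\mathbb R^d\times(0,\infty)$. Then*
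$$
\|k\|_{L^\infty}+\|Df\|_{C^{1,\gamma}}\le C,
$$
*where $C$ and $\gamma\in(0,1)$ depend only on $d$, $c$ and $\mathcal K$. If $k$ is smooth, then so is $f$.*

*Proof.* There are two divergence forms:
$$
Qf=\Delta f-\partial_s\frac{\rho(\nabla f)^2}{f_s},\qquad\frac2{f_s}Qf=\operatorname{div}\big(DA(Df)\big),\quad A(\xi,a):=\frac{\rho(\xi)^2}a+a.\tag{3.4}
$$
Testing the first against bump functions on unit balls bounds the local averages of $k$, and hence $k$ itself.

In the second, $D^2A$ is positive definite on $\mathcal K$, and the boundary condition is the conormal condition $A_a(Df)=0$. The local De Giorgi–Nash theory for conormal problems [LU, Chapter 10, §2] bounds $Df$ in $C^\gamma$. Each $x$-derivative of $f$ then solves a linear conormal problem in divergence form with $C^\gamma$ coefficients and data, so it is bounded in $C^{1,\gamma}$. The equation controls $f_{ss}$. Higher regularity follows by iteration. ∎

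By Lemma 3.1, horizontal translates of $f$, minus suitable constants, subconverge in $C^2_{\rm loc}$ to solutions of (3.3).

**Lemma 3.2 (Flat solutions).** *Let $f$ solve (3.3), with $f_s\geq1/c$ and $\nabla f\equiv\xi$ constant. Then $\rho(\xi)=1$.*

*Proof.* By (3.4), the bounded function $J(s):=\rho(\xi)^2/f_s$ satisfies $J'=J-1$. Hence $J\equiv1$. The boundary condition gives $J(0)=\rho(\xi)$. ∎

We call $f\in C^2(\mathbb R^d\times[0,\infty))$ *admissible* if
$$
\rho(\nabla f)\le f_s\le1\quad\text{everywhere},\qquad f_s=\rho(\nabla f)\quad\text{for }s=0.
$$
An admissible function satisfies $|\nabla f|\le\beta$ and $f_s\ge1/c$.

**Proposition 3.3 (Sharp gradient bound).** *If $u$ is a front, then $c\ge1$ and $f$ is admissible.*

*Proof.* Let $\Lambda:=\sup|\nabla f(\cdot,0)|$. Apply Lemma 2.1 to $-c\Lambda u_y-\partial_eu$, for horizontal unit vectors $e$. By (3.1), this gives $|\nabla f|\le\Lambda$ for all $s$.

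A suitable limit $\tilde f$ of translates satisfies $\partial_e\tilde f(0,0)=\Lambda$ for some unit vector $e$. The function $w=\partial_e\tilde f$ attains its maximum at $(0,0)$. It also satisfies
$$
w_s=\nabla\rho(\nabla\tilde f)\cdot\nabla w\quad\text{on the boundary},\tag{3.5}
$$
so $w_s(0,0)=0$. By Hopf's lemma $w\equiv\Lambda$, and thus $\nabla\tilde f\equiv\Lambda e$. Lemma 3.2 yields $c^{-2}+\Lambda^2=1$.

It follows that $-cu_y=1/\rho(\nabla f)\ge u$ on $\Gamma$. By Lemma 2.1, the inequality $-cu_y\ge u$ holds in $\Omega$, and this means $f_s\le1$. ∎

When $c=1$ we obtain $\nabla f=0$ and $f_s=1$. This proves the statements of Theorem 1.2 for $c\le1$. From now on $c>1$.

## 4. The two-point estimate

For functions on $\mathbb R^d$, set
$$
F[h]:=\Delta h-\tfrac12\big(\beta^2-|\nabla h|^2\big).\tag{4.1}
$$
If $W=e^{h/2}$, then $F[h]=\frac2W\big(\Delta W-\frac{\beta^2}4W\big)$. We use the following representation theorem [CL82].

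*Every positive solution of $\Delta W=\frac{\beta^2}4W$ in $\mathbb R^d$ equals $\int e^{\beta\theta\cdot x/2}d\mu(\theta)$ for a measure $\mu$ on $\mathbb S^{d-1}$.*

The measure is unique, because the Laplace transform is injective. Thus the entire solutions of $F[h]=0$ are exactly the functions $h_\mu:=\phi_\mu/c$. They are convex and $\beta$-Lipschitz.

### 4.1. Approximate maxima

We need a form of the Omori–Yau principle that allows a boundary.

**Lemma 4.1.** *Let $\mathcal O\subset\mathbb R^n$ be open. Let $\Phi(Y,s)$ be continuous and bounded above on $\overline{\mathcal O}\times[0,\infty)^k$, and $C^2$ on $\mathcal O\times[0,\infty)^k$. Suppose that the supremum of $\Phi$ over $Y\in\partial\mathcal O$ is smaller than $\sup\Phi$, and that*
$$
\partial_{s_j}\Phi\ge-|\nabla_Y\Phi|\qquad\text{whenever }s_j=0.
$$
*Then there is a sequence of points along which $\Phi\to\sup\Phi$, $D\Phi\to0$ and $D^2\Phi\le o(1)\,\mathrm{Id}$.*

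*Proof.* Put $\langle v\rangle:=\sqrt{1+|v|^2}$, and maximize $\Phi-\delta\langle Y\rangle-2\delta\sum_j\langle s_j-1\rangle$. As $\delta\to0$, the values of $\Phi$ at the maximum points tend to $\sup\Phi$. So for small $\delta$ these points have $Y\in\mathcal O$ and $|\nabla_Y\Phi|\le\delta$. If $s_j=0$, the $s_j$-derivative of the penalized function would be at least $(\sqrt2-1)\delta>0$. The maximum is therefore interior, and the conclusion follows. ∎

### 4.2. The kernels

Let $K:=26c^2d$, so that $L=3K$. For $r=q^2\ge0$ and $s\ge0$, define
$$
G^+(r,s):=Kq\big(2+e^{-qs/K}\big),\qquad G^-(r,s):=Kq+rs,
$$
and, for $z\in\mathbb R^d$,
$$
\psi^\pm(z,s):=\max_{|\xi|\le\beta}\Big\{\xi\cdot z+G^\pm\big(1-\rho(\xi),s\big)\Big\}.\tag{4.2}
$$
Since $1-\rho\le1-\rho^2=\beta^2-|\xi|^2$, the Cauchy–Schwarz inequality gives the second of the bounds
$$
\psi^\pm(z,s)\ge\beta|z|,\qquad\psi^\pm(z,0)\le\beta\sqrt{|z|^2+L^2}.\tag{4.3}
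$$
The first follows by taking $|\xi|=\beta$.

**Lemma 4.2 (Hessian of the kernels).** *The maximum in (4.2) is attained at a unique $\xi$, and $|\xi|<\beta$. The functions $\psi^\pm$ are smooth, with $\nabla_z\psi^\pm=\xi$ and $\psi^\pm_s=G^\pm_s$. With $q^2=1-\rho(\xi)$, we have*
$$
D^2\psi^\pm[(Z,T)]\le\frac{4c^2q|Z|^2+9q^3T^2}K\qquad\text{for all }(Z,T)\in\mathbb R^d\times\mathbb R.\tag{4.4}
$$

*Proof.* With $t=qs/K$, we compute
$$
G^+_r=\frac K{2q}\big(2+(1-t)e^{-t}\big),\qquad G^+_{rr}=-\frac K{4q^3}\big(2+(1+t-t^2)e^{-t}\big),
$$
$$
G^+_s=-re^{-t},\qquad G^+_{rs}=-\Big(1-\frac t2\Big)e^{-t},\qquad G^+_{ss}=\frac{q^3}Ke^{-t}.
$$
Hence $G=G^+$ satisfies
$$
G_r\ge\frac K{2q},\qquad-G_{rr}\ge\frac K{4q^3},\qquad|G_{rs}|\le1,\qquad G_{ss}\le\frac{q^3}K.
$$
The same bounds are immediate for $G=G^-$.

Let $\chi(\xi,s):=G(1-\rho(\xi),s)$. For $|\xi|<\beta$ we have $D^2\rho\ge c^{-2}\mathrm{Id}$, so
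$$
P:=-D^2_\xi\chi=G_rD^2\rho-G_{rr}\nabla\rho\otimes\nabla\rho\ \ge\ \frac K{2c^2q}\mathrm{Id}+\frac K{4q^3}\nabla\rho\otimes\nabla\rho.\tag{4.5}
$$
Thus $\chi$ is strictly concave in $\xi$. Its radial derivative tends to $-\infty$ as $|\xi|\to\beta$. The maximizer is therefore unique and interior, and it is smooth in $(z,s)$ by the implicit function theorem. Differentiating twice gives
$$
D^2\psi[(Z,T)]=P^{-1}[Z-TG_{rs}\nabla\rho]+G_{ss}T^2.
$$
By (4.5), $P^{-1}[Z]\le2c^2q|Z|^2/K$ and $P^{-1}[\nabla\rho]\le4q^3/K$. These bounds imply (4.4). ∎

### 4.3. The comparison argument

We now double variables, as in the theory of viscosity solutions [CIL92].

**Proposition 4.3 (Two-point comparison).** *Let $f$ be admissible. Let $O$ be a ball in $\mathbb R^d$ or all of $\mathbb R^d$, and let $h\in C^2(O)\cap C(\overline O)$. Fix a sign, and set*
$$
\Phi(x,x',s):=\pm\big(f(x,s)-s-h(x')\big)-\psi^\pm(x-x',s)
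$$
*for $x\in\mathbb R^d$, $x'\in\overline O$ and $s\ge0$. Assume the following.*

1. *The function $\Phi$ is bounded above, and $\Phi\le0$ for $x'\in\partial O$.*
2. *For each $\sigma>0$ there is $\varepsilon>0$ such that, wherever $\Phi>\sigma$, the numbers $\pm E[f](x,s)$ and $\mp F[h](x')$ are nonnegative and have sum at least $\varepsilon$.*

*Then $\Phi\le0$.*

*Proof.* Suppose that $\sup\Phi>0$. Let $\xi$ denote the maximizer in (4.2) at $(x-x',s)$, and let $r=q^2=1-\rho(\xi)$.

*Step 1. First order conditions.* We have $\nabla_x\Phi=\pm\nabla f-\xi$ and $G^\pm_s(r,0)=\mp r$. The function $\rho$ is even and $1$-Lipschitz. Hence, at $s=0$,
$$
\Phi_s=\pm\big(\rho(\nabla f)-\rho(\xi)\big)\ge-|\nabla_x\Phi|.
$$
So Lemma 4.1 applies. Along the sequence it provides,
$$
\nabla f=\pm\xi+o(1),\qquad\nabla h=\pm\xi+o(1),\qquad f_s=1\pm G^\pm_s+o(1).
$$
Thus $f_s\ge\rho(\xi)+o(1)$ for the upper sign, and $f_s=\rho(\xi)+o(1)$ for the lower sign. Since $f_s\ge1/c$, the definitions (3.2) and (4.1) give
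$$
\pm Qf\ge\pm\big(E[f]+r\big)+o(1),\qquad\Delta h=F[h]+r-\frac{r^2}2+o(1).\tag{4.6}
$$

*Step 2. Second order conditions.* Let $e_1,\dots,e_d$ be the standard basis of $\mathbb R^d$, and let $e_0:=0$. Put $T_0:=1/(cf_s)$ and $T_i:=-\partial_if/f_s$ for $i\geq1$. Then
$$
Qf=\sum_{i=0}^dD^2f[(e_i,T_i)],\qquad\sum_{i=0}^dT_i^2=\frac{\rho(\nabla f)^2}{f_s^2}\le1.
$$
We move the two points at different rates. Let $(\alpha,\alpha')=(1,1-q)$ for the upper sign, and $(\alpha,\alpha')=(1-q,1)$ for the lower sign. Evaluate $D^2\Phi\le o(1)\mathrm{Id}$ on the vectors $(\alpha e_i,\alpha'e_i,\alpha T_i)$, and sum over $i$. Since $|\alpha-\alpha'|=q$, estimate (4.4) and the choice of $K$ give
$$
\pm\big(\alpha^2Qf-\alpha'^2\Delta h\big)\le\frac{(4c^2d+9)q^3}K+o(1)\le\frac{q^3}2+o(1).\tag{4.7}
$$

*Step 3. The contradiction.* We insert (4.6) into (4.7). The terms involving only $r$ are, for the upper and the lower sign respectively,
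$$
r-(1-q)^2\Big(r-\frac{r^2}2\Big)\ge q^3,\qquad r-\frac{r^2}2-(1-q)^2r=2q^3-\frac32q^4\ge\frac{q^3}2.
$$
Therefore $\pm\alpha^2E[f]\mp\alpha'^2F[h]\le o(1)$. On the other hand, assumption 2 with $\sigma=\frac12\sup\Phi$ bounds this quantity from below by $(1-q)^2\varepsilon$. Since $q\le\sqrt{1-1/c}<1$, this is impossible. ∎

By (4.3), the conclusions for the two signs together give
$$
|f(x,0)-h(x')|\le\beta\sqrt{|x-x'|^2+L^2}.\tag{4.8}
$$
For $h=h_\mu$, this is (1.3) divided by $c$.

**Proposition 4.4 (The measure of a front).** *For every front there is a measure $\mu$ such that (1.3) holds.*

*Proof.* We first note that
$$
\pm\big(f(x,s)-s-f(x',0)\big)\le\psi^\pm(x-x',s).\tag{4.9}
$$
For the upper sign, this follows from $f_s\le1$ and $|\nabla f|\le\beta$. For the lower sign, the left side is the average of $-\nabla f\cdot(x-x')+(1-f_s)s$ over the segment from $(x',0)$ to $(x,s)$. Since $1-f_s\le1-\rho(\nabla f)$, we can take $\xi=-\nabla f$ in (4.2).

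Let $W_R$ solve $\Delta W_R=\frac{\beta^2}4W_R$ in $B_R\subset\mathbb R^d$, with boundary values $e^{f(\cdot,0)/2}$. It is positive. For $0<\delta<\min W_R$, set $h^\pm:=2\log(W_R\pm\delta)$. Then
$$
\mp F[h^\pm]=\frac{\beta^2\delta}{2(W_R\pm\delta)}
$$
has a positive lower bound in $B_R$. As $E[f]=0$, assumption 2 of Proposition 4.3 holds for $h^\pm$ with the corresponding sign. By (4.9), $\Phi\le\pm(f(x',0)-h^\pm(x'))$, which gives assumption 1.

Letting $\delta\to0$, we obtain (4.8) for $h=2\log W_R$ and $x'\in B_R$. In particular, the functions $W_R$ are locally bounded above and away from zero, uniformly in $R$. A subsequence converges to a positive entire solution, and the representation theorem provides $\mu$. ∎

## 5. Existence and uniqueness

### 5.1. Construction of convex fronts

**Proposition 5.1 (Existence).** *For every measure $\mu$ there is a front that satisfies (1.3) and for which $f$ is smooth and convex in $(x,s)$.*

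*Proof.* Put $h=h_\mu$. For $\lambda\in(0,1]$, we first find an admissible solution of the damped equation
$$
E[f]=\lambda\big(f-s-h(x)\big).\tag{5.1}
$$

*Step 1. A periodic problem.* Let $j\ge2$. Restrict $h$ to $[-j,j]^d$, extend it by even reflections, and mollify at scale $1/j$. The result $g_j$ is smooth and $4j$-periodic in each variable. Moreover $|\nabla g_j|\le\beta$, and $g_j\to h$ locally uniformly.

For $\tau\in[0,1]$, put $b_\tau:=\tau+(1-\tau)/c$. We seek periodic solutions, with $f_s>0$, of
$$
E[f]=\lambda(f-b_\tau s-\tau g_j)\quad\text{for }0<s<j,\qquad f_s=\rho(\nabla f)\quad\text{for }s\in\{0,j\}.\tag{5.2}
$$
For $\tau=0$, one solution is $f=s/c+(1/c-1)/\lambda$.

Let $\mathcal L$ be the linearization of $E$ at a solution. It has no zeroth order term. By the maximum principle and Schauder theory [GT, §6.7], the operator $\mathcal L-\lambda$ with the oblique condition (3.5) is invertible. The set of $\tau$ for which (5.2) is solvable is therefore open.

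To see that it is closed, differentiate (5.2):
$$
\mathcal L(\partial_ef)=\lambda(\partial_ef-\tau\partial_eg_j),\qquad\mathcal Lf_s=\lambda(f_s-b_\tau).
$$
The first equation, (3.5) and Hopf's lemma give $|\nabla f|\le\beta$. The boundary values of $f_s$ then lie in $[1/c,1]$. By the second equation, $1/c\le f_s\le1$ everywhere. Lemma 3.1 yields
$$
\lambda\|f-b_\tau s-\tau g_j\|_{L^\infty}+\|Df\|_{C^{1,\gamma}}\le C(d,c).\tag{5.3}
$$
So (5.2) has a solution for $\tau=1$.

For this solution and a unit vector $(e,e')\in\mathbb R^d\times\mathbb R$, let $w:=f_s-e\cdot\nabla f-e'/c$. Then $w\ge0$ on the boundary. Since $\rho(\nabla g_j)\le1$, we also have
$$
\mathcal Lw=\lambda w-\lambda\big(1-e\cdot\nabla g_j-e'/c\big)\le\lambda w.
$$
Hence $w\ge0$, which means $f_s\ge\rho(\nabla f)$.

Letting $j\to\infty$, we obtain an admissible solution $f$ of (5.1). It satisfies $|f-s-h|\le C/\lambda$ and $\|Df\|_{C^{1,\gamma}}\le C$.

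*Step 2. An estimate independent of $\lambda$.* Apply Proposition 4.3 with $O=\mathbb R^d$. Since $h$ is $\beta$-Lipschitz, (4.3) gives
$$
\Phi\le\pm\big(f(x,s)-s-h(x)\big)=\pm\lambda^{-1}E[f].
$$
As $F[h]=0$, both assumptions hold. We conclude that $f$ satisfies (4.8).

*Step 3. Convexity.* We use a concavity maximum principle in the manner of Korevaar [Ko83]. For $p_i=(x_i,s_i)$, $i=1,2$, and $p_0=\frac12(p_1+p_2)$, let
$$
\Phi(p_1,p_2):=f(p_0)-\tfrac12f(p_1)-\tfrac12f(p_2).
$$
The function $s+h(x)$ is convex. Hence (5.1) gives
$$
\lambda\Phi\le E[f](p_0)-\tfrac12E[f](p_1)-\tfrac12E[f](p_2),\tag{5.4}
$$
and in particular $\Phi$ is bounded above. If $s_i=0$, admissibility gives
$$
2\,\partial_{s_i}\Phi=f_s(p_0)-f_s(p_i)\ge\rho(\nabla f(p_0))-\rho(\nabla f(p_i))\ge-2|\nabla_{x_i}\Phi|.
$$
So Lemma 4.1 applies. Along its sequence, $Df(p_i)-Df(p_0)\to0$. Moving both points by the same vector, we also find
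$$
D^2f(p_0)\le\tfrac12D^2f(p_1)+\tfrac12D^2f(p_2)+o(1)\mathrm{Id}.
$$
Since $D^2f$ is bounded and $E$ is elliptic, the right side of (5.4) is at most $o(1)$. Thus $\Phi\le0$, and $f$ is convex.

*Step 4. The limit.* By Step 2 and the uniform bound on $Df$, a subsequence converges in $C^2_{\rm loc}$ as $\lambda\to0$. The limit $f$ is a convex admissible solution of (3.3) that satisfies (4.8). It is smooth by Lemma 3.1.

Define $u$ by $u(x,cf(x,s))=e^{-s}$. It solves (1.1) above the graph of $\phi=cf(\cdot,0)$. Hypotheses (i) and (iii) follow from the bounds on $Df$. Finally, $f_s\le1$ gives $u\le e^{-(y-\phi(x))/c}$, which implies (ii). ∎

### 5.2. Uniqueness

For $\beta$-Lipschitz functions on $\mathbb R^d$, write $g_1\sim g_2$ if
$$
\limsup_{|x-x'|\to\infty}\big(|g_1(x)-g_2(x')|-\beta|x-x'|\big)\le0.
$$
This relation is symmetric. It is also transitive, as one sees by passing through the midpoint of $x$ and $x'$. Estimate (1.3) implies $f(\cdot,0)\sim h_\mu$.

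**Lemma 5.2 (Rigidity).** *Suppose that $g_1\sim g_2$, where either*

* *(a) $g_i=h_{\mu_i}$ for two measures, or*
* *(b) $g_i=f_i(\cdot,0)$ for two fronts of speed $c$.*

*Then $g_1=g_2$.*

*Proof.* By symmetry, suppose that $g_1>g_2$ somewhere. Let $\ell(z):=\beta\sqrt{|z|^2+\delta^2}$. For small $\delta>0$,
$$
\sigma:=\sup_{x,z}\big\{g_1(x+z)-g_2(x)-\ell(z)\big\}>0.
$$
Since $g_1\sim g_2$, the number $\sigma$ is finite, and a maximizing sequence $(x_k,z_k)$ has bounded $z_k$. We may assume that $z_k\to z_0$. Translate both functions by $x_k$, subtract $g_2(x_k)$, and pass to a limit, denoted by a tilde.

In case (a), $\tilde g_1(\cdot+z_0)-\tilde g_2$ is a difference of solutions of $F=0$ that attains its maximum at the origin. It is therefore constant. So every pair $(x,z_0)$ attains the value $\sigma$. Differentiating in $z$ gives $\nabla\tilde g_1\equiv\nabla\ell(z_0)$. As $|\nabla\ell|<\beta$, this contradicts $F[\tilde g_1]=0$.

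In case (b), we apply (2.1) to translates of the two fronts. This extends the inequality from $s=0$ to all levels:
$$
f_1(x+z,s)-f_2(x,s)\le\sigma+\ell(z)\qquad\text{for all }x,z,s.
$$
Thus $w:=\tilde f_1(x+z_0,s)-\tilde f_2(x,s)$ attains its maximum at $(0,0)$. There $\nabla w=0$, and the boundary condition gives $w_s=0$. By Hopf's lemma, $w$ is constant. As before, $\nabla\tilde f_1\equiv\nabla\ell(z_0)$, which contradicts Lemma 3.2. ∎

*Proof of Theorem 1.2.* The case $c\le1$ was settled in Section 3. Let $c>1$. By Proposition 4.4, every front satisfies (1.3) for some measure. By Lemma 5.2(a), this measure is unique.

Conversely, Proposition 5.1 gives a front for each measure. By Lemma 5.2(b), two fronts with the same measure have the same fresh region, and by (2.1) they coincide.

In particular, every front is one of those constructed in Proposition 5.1, so its function $f$ is smooth and convex. Hence $\phi$ is smooth and convex. The set
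$$
\{(x,y,s):(x,y)\in\overline\Omega,\ 0\le s\le-\log u(x,y)\}=\{(x,y,s):s\ge0,\ y\ge cf(x,s)\}
$$
is also convex, and therefore $\log u$ is convex in $\Omega$. ∎

*Proof of Corollary 1.3.* (a) By uniqueness, the correspondence between fronts and measures commutes with the action of $O(d)$. Multiplying $\mu$ by a constant translates the front in $y$. So the radial fronts correspond to the multiples of the uniform measure.

For such a measure, Laplace's method gives the stated expansion with $\phi_\mu$ in place of $\phi$. Taking $x'=x\pm Tx/|x|$ in (1.3), we get
$$
\limsup_{|x|\to\infty}|\phi(x)-\phi_\mu(x)|\le m\big(\sqrt{T^2+L^2}-T\big).
$$
The right side tends to zero as $T\to\infty$.

(b) The formula for $\phi_\infty$ follows from (1.2) and the boundedness of $\phi-\phi_\mu$. For $\theta\in\mathbb S^{d-1}$, dominated convergence gives $\phi_\mu(t\theta)-mt\to2c\log\mu(\{\theta\})$, which may be $-\infty$. Use (1.3) with $x=t\theta$, first for $x'=t\theta/2$ and then for $x'=2t\theta$. This yields
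$$
\lim_{t\to\infty}\big(\phi(t\theta)-mt\big)=2c\log\mu(\{\theta\}).\tag{5.5}
$$
If $\phi-\phi_\infty$ is bounded, then by (5.5) the points of $\operatorname{supp}\mu$ are atoms with masses bounded away from zero. The support is therefore finite. The converse is immediate from (1.2).

(c) By (b), the boundedness condition is equivalent to $\operatorname{supp}\mu=\{\theta_1,\dots,\theta_k\}$. By (5.5), the conditions on the limits then say that $\mu=\sum_ie^{b_i/(2c)}\delta_{\theta_i}$. ∎
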